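# Whitney's Extension Problem for Convex Functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** When does a function on a compact set $E\subset\mathbb R^n$ extend to a convex function of class $C^1$? The known criteria require the gradient to be prescribed as well. We solve the problem from the values alone, and more generally we decide when the graph of a convex $C^1$ function can pass between two compact sets. The criterion is a Glaeser refinement with one additional, nonlocal rule. We show that $6n+7$ refinements suffice, and we deduce a finiteness principle.

We also find the Hölder regularity that finite subsets can certify. If all subsets of a certain bounded size have convex interpolants with $1$-Lipschitz gradient, then there is a convex extension of class $C^{1,\alpha}$ for any given $\alpha<1/(2^n-1)$. This threshold is sharp. No strong convexity is assumed.

## 1. Introduction

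Let $n\ge1$. We give $C^1(\mathbb R^n)$ the topology of locally uniform convergence of functions and gradients. For $0<\alpha\le1$ we put
$$[\nabla F]_\alpha=\sup_{x\ne y}\frac{|\nabla F(x)-\nabla F(y)|}{|x-y|^\alpha}.$$
Balls $B(q,r)$ are closed, and $\#(S)$ is the cardinality of $S$.

Whitney's extension problem [15] was solved for $C^1$ by Glaeser [10] and for $C^m$ by Fefferman [7]. Building on [8], Jiang, Luli and O'Neill [12] extended this solution to convex constraints on the values of the extension, such as nonnegativity. Convexity of the extension itself lies outside that theory.

**Problem 1.1** (Convex extension). Given a compact set $E\subset\mathbb R^n$ and $f:E\to\mathbb R$, decide whether some convex $F\in C^1(\mathbb R^n)$ equals $f$ on $E$.

When $\nabla F|_E$ is also prescribed, the problem was solved by Azagra and Mudarra [2]; see also [1, 14]. When only the values are given, the closest work we know is that of Drake [5]. She proved a finiteness principle for convex $C^{1,1}$ functions on the line. In $\mathbb R^n$, she showed that if all subsets of bounded size have $\mu$-strongly convex interpolants with $[\nabla F]_1\le M$, then $f$ has a convex extension with $[\nabla F]_1\le CM^2/\mu$. This bound gives nothing as $\mu\to0$. For recent work on monotone interpolation, see [11].

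We treat Problem 1.1 as a special case of the following.

**Problem 1.2** (Smooth convex selection). Given nonempty compact sets $E_-,E_+\subset\mathbb R^n\times\mathbb R$, decide whether there is a convex $F\in C^1(\mathbb R^n)$ such that
$$F(x)\ge a\ \text{ for }(x,a)\in E_-,\qquad F(y)\le b\ \text{ for }(y,b)\in E_+ .$$

For $S\subset E_-\cup E_+$, we say that a convex $C^1$ function *solves* $S$ if it satisfies these inequalities on $S\cap E_-$ and $S\cap E_+$.

To state the answer we need some definitions. Throughout, $\xi=(x,a)$ and $\xi'=(x',a')$ denote points of $E_-$, and $\eta=(y,b)$ denotes a point of $E_+$. For $g\in\mathbb R^n$, set $\ell_\xi(g)=x\cdot g-a$ and $\ell_\eta(g)=y\cdot g-b$. Then
$$D_{\xi\eta}(g):=\ell_\xi(g)-\ell_\eta(g)=b-a-g\cdot(y-x)$$
is the height of $\eta$ above the plane through $\xi$ with slope $g$. Let
$$K(\xi)=\{g\in\mathbb R^n: D_{\xi\eta}(g)\ge0\text{ for all }\eta\in E_+\}.$$

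**Definition 1.3.** A *bundle* is a family $H=(H(\xi))_{\xi\in E_-}$ of possibly empty closed convex *fibers* $H(\xi)\subset K(\xi)$. A point $\eta$ is *tight* for $\xi$ if $D_{\xi\eta}$ vanishes on all of $H(\xi)$. Two points $\xi,\xi'$ are *linked* if some $\eta\in E_+$ is tight for both.

The *convex Glaeser refinement* of $H$ is the bundle whose fiber at $\xi$ consists of all $g\in H(\xi)$ such that

- **(G1)** $\operatorname{dist}(g,H(\xi'))\to0$ as $\xi'\to\xi$;
- **(G2)** $g\in H(\xi')$ for every $\xi'$ linked to $\xi$.

A bundle is *stable* if it equals its refinement. We write $H_t$ for the $t$-th refinement of $H_0$.

Rule (G1) is the classical one. Rule (G2) records that a differentiable convex function has only one supporting plane at each point. For example, let $f(x)=|x|$ on $\{0,\pm1,\pm2\}$. The origin links the points above $1$ and $-1$, whose fibers are $\{1\}$ and $\{-1\}$. So one refinement produces an empty fiber.

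The solutions in [7, 12] have two parts. An induction on the dimension of the fibers, going back to [10, 3], shows that the refinement terminates. (For (G1) alone, see also [4].) A partition of unity then assembles local solutions. Convexity obstructs this scheme in three ways.

1. Partitions of unity destroy convexity.
2. Links join distant points, and new links appear as the fibers shrink.
3. The classical termination argument needs large fibers to stabilize first. Here a fiber of full dimension may be crushed by a link that appears late.

Our results are as follows.

**Theorem 1.4** (Qualitative Main Theorem). *Let $H_0(\xi)=K(\xi)$. Problem 1.2 has a solution if and only if every fiber of $H_{6n+7}$ is nonempty. In that case $H_{6n+7}$ is stable.*

**Theorem 1.5** (Finiteness Principle). *Let $k^\sharp=3(n+1)^{6n+8}$. Problem 1.2 has a solution if and only if some compact subset of $C^1(\mathbb R^n)$ contains a solution of every $S\subset E_-\cup E_+$ with $\#(S)\le k^\sharp$.*

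The next theorem determines how much regularity survives the passage from finite subsets to the whole set.

**Theorem 1.6** (Quantitative Main Theorem). *Let $0<\alpha\le1$ and*
$$\alpha_n=\frac1{(1+1/\alpha)^n-1}.$$

1. *If $0<\alpha'<\alpha_n$, there are $k^\sharp$ and $C$, depending only on $n,\alpha,\alpha'$, with the following property. Let $E\subset\mathbb R^n$ be bounded, $f:E\to\mathbb R$ and $M>0$. Suppose that on each $S\subset E$ with $\#(S)\le k^\sharp$, $f$ agrees with a convex function $F^S$ satisfying $[\nabla F^S]_\alpha\le M$. Then $f$ has a convex extension $F$ with*
$$[\nabla F]_{\alpha'}\le CM(\operatorname{diam}E)^{\alpha-\alpha'}.$$
2. *If $\alpha_n<\alpha'\le1$, no such $k^\sharp$ and $C$ exist.*

For $\alpha=1$, the thresholds in dimensions $1,2,3,\dots$ are $1,\frac13,\frac17,\dots$. We do not settle the endpoint $\alpha'=\alpha_n$ for $n\ge2$. We also do not treat convex extensions of class $C^m$ with $m\ge2$.

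Section 2 gives applications. Section 3 proves termination, and Section 4 collects preliminaries. Theorems 1.4 and 1.5 are proved in Section 5. Sections 6 and 7 prove Theorem 1.6(1) by slicing the fibers across a long direction and inducting on the dimension. Fixing coordinates along long directions of the fibers is an idea from [6, 8, 9]. The new difficulty is that the relevant distance between two points depends on the slopes being selected. Section 8 proves Theorem 1.6(2).

## 2. Applications

**Extension and restricted range.** In Problem 1.1, $f$ must be continuous, and we take both $E_-$ and $E_+$ to be its graph. To require $f_-\le F\le f_+$ on $E$, with $f_\pm$ bounded, take $E_\pm$ to be the closures of the graphs of $f_\pm$.

**Nonnegative convex extension.** Suppose $E\subset B(0,R)$. Add the points $(x,0)$ with $|x|\le2R$ to $E_-$. Any solution $F$ has an affine minorant. So for large $\lambda$, the function $F+\lambda(|x|-R)_+^2$ is a solution that is nonnegative everywhere.

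**Constraints on the gradient.** In Problem 1.1 we may also require $\nabla F(x)\in\mathcal K(x)$ for given closed convex sets $\mathcal K(x)$. One starts from $H_0=K\cap\mathcal K$. The proof of Theorem 1.4 applies unchanged, because the function it constructs is supported at $x$ by a plane with slope in $H_0(x)$.

**Smooth convex bodies.** Let $P,Q\subset\mathbb R^n$ be nonempty compact sets, with $0$ interior to the convex hull of $P$. Is there a convex body with $C^1$ boundary that contains $P$ and whose interior misses $Q$? This is Problem 1.2 with
$$E_-=Q\times\{1\},\qquad E_+=(P\times\{1\})\cup\{(0,0)\}.$$
Given the body, the square of its gauge is a solution. Given a solution $F$, take the body $\{F+(|x|-R)_+^2\le1\}$ with $P\subset B(0,R)$. For $P=Q$, Theorem 1.4 therefore decides whether $P$ lies on a closed convex $C^1$ hypersurface.

## 3. Termination Lemma

Although large fibers may collapse late, we show that a late change always produces a small fiber.

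**Lemma 3.1** (Termination Lemma). *Let $H_0$ be any bundle, let $0\le j\le n+1$, and put $T_j=6(n+1-j)$. If $t\ge T_j$ and $\dim H_t(\xi)\ge j$, then $H_t(\xi)=H_{T_j}(\xi)$.*

*In particular, if all fibers of $H_{6n+7}$ are nonempty, then $H_{6n+7}=H_{6n+6}$, and this bundle is stable.*

*Proof.* We use downward induction on $j$. The case $j=n+1$ is vacuous. Let $j\le n$ and $T=T_{j+1}$. The induction hypothesis says:

**(3.1)** If $t\ge T$ and $H_t(\xi)\ne H_T(\xi)$, then $\dim H_t(\xi)\le j$.

Below, $p=(p_0,\dots,p_j)$ is a tuple of vectors, and $p\subset S$ means that all its entries lie in $S$. "At time $t$" means with respect to $H_t$. Rule (G1) gives two facts.

**(3.2)** If $\xi_i\to\xi$, $\eta_i\to\eta$, and $\eta_i$ is tight for $\xi_i$ at time $t$, then $\eta$ is tight for $\xi$ at time $t+1$.

**(3.3)** Suppose $\zeta_i\to\zeta$, $\dim H_t(\zeta_i)\le j$, and tuples $p^i\subset H_t(\zeta_i)$ converge to an affinely independent tuple $p$. Then $H_{t+1}(\zeta)\subset\operatorname{aff}p$.

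We first show that $j$-dimensional fibers acquire their affine hulls early. Let $\mathcal Z$ be the closure of the set of pairs $(\zeta,p)$ with $\dim H_{T+1}(\zeta)\le j$ and $p\subset H_{T+1}(\zeta)$.

**Claim 3.2.** *Let $t\ge T+1$, $H_t(\xi)\ne H_T(\xi)$ and $p\subset H_t(\xi)$. Then there is $\zeta$ with $(\zeta,p)\in\mathcal Z$ such that either $\zeta=\xi$, or some $\eta$ is tight for $\xi$ at time $T$ and $D_{\zeta\eta}=0$ on $p$.*

*Proof of Claim 3.2.* For $t=T+1$, take $\zeta=\xi$ and use (3.1). In passing from $t$ to $t+1$, we may assume $H_t(\xi)=H_T(\xi)$. Let $p\subset H_{t+1}(\xi)$, and pick $g\in H_t(\xi)\setminus H_{t+1}(\xi)$. Note that $g\in H_{T+1}(\xi)$.

Suppose $g$ violates (G2) at time $t$, through a point $\xi'$ linked to $\xi$ by $\eta$. Then $H_t(\xi')\ne H_T(\xi')$, since otherwise the same violation would occur at time $T$. Also $p\subset H_t(\xi')$. Take the $\zeta$ given by the claim for $\xi'$. In either alternative, $\ell_\zeta=\ell_{\xi'}$ on $p$. Since $\ell_{\xi'}=\ell_\eta$ on $p$, we get $D_{\zeta\eta}=0$ on $p$. Finally, $\eta$ is tight for $\xi$ at time $t$, hence at time $T$.

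Suppose $g$ violates (G1) at time $t$, along a sequence $\xi_i\to\xi$. As $g\in H_{T+1}(\xi)$, we have $H_t(\xi_i)\ne H_T(\xi_i)$ for large $i$. Choose $p^i\subset H_t(\xi_i)$ converging to $p$, apply the claim to $\xi_i$ and $p^i$, and pass to a convergent subsequence. In the second alternative, (3.2) shows that the limit $\eta$ is tight for $\xi$ at time $T+1$, hence at time $T$. ∎

We deduce:

**(3.4)** If $t\ge T+3$ and $\dim H_t(\xi)=j$, then $H_{T+3}(\xi)$ and $H_t(\xi)$ have the same affine hull.

This is clear if $H_t(\xi)=H_T(\xi)$. Otherwise apply Claim 3.2 to an affinely independent $p\subset H_t(\xi)$. By (3.3), $H_{T+2}(\zeta)\subset\operatorname{aff}p$. So either $\zeta=\xi$, or $\zeta$ is linked to $\xi$ at time $T+2$. In both cases $H_{T+3}(\xi)\subset\operatorname{aff}p$.

Next we show that the fibers stop shrinking within these affine hulls. Call $(\xi,p,q)$ a *gap at time $t$* if $\dim H_t(\xi)=j$, the tuple $p\subset H_t(\xi)$ is affinely independent, and $q\in\operatorname{aff}p\setminus H_t(\xi)$. Let $\mathcal W$ be the closure of the set of gaps at time $T+4$.

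Write $\xi\sim_p\zeta$ if $\xi=\zeta$, or if $\ell_\xi=\ell_\eta=\ell_\zeta$ on $p$ for some $\eta\in E_+$. This relation is transitive, and it is closed in $(\xi,\zeta,p)$.

**Claim 3.3.** *If $(\xi,p,q)$ is a gap at time $t\ge T+4$, then $(\zeta,p,q)\in\mathcal W$ for some $\zeta\sim_p\xi$.*

*Proof of Claim 3.3.* This is trivial for $t=T+4$. Consider a gap at time $t+1$. By (3.4), $H_{T+3}(\xi)\subset\operatorname{aff}p$. If $q\notin H_t(\xi)$, we have a gap at time $t$ and are done. So assume $q\in H_t(\xi)$.

Suppose $q$ violates (G2) at time $t$ through $\xi'$. Then $p\subset H_t(\xi')$ and $\xi'\sim_p\xi$. If $\dim H_t(\xi')>j$, then $H_t(\xi')=H_{T+3}(\xi')$ by (3.1), and the link was already present at time $T+3$. This would give $q\in H_{T+4}(\xi)\subset H_t(\xi')$, a contradiction. So $(\xi',p,q)$ is a gap at time $t$, and the claim for $\xi'$ applies.

Suppose $q$ violates (G1) at time $t$ along $\xi_i\to\xi$. Since $q\in H_{T+1}(\xi)$, (3.1) gives $\dim H_t(\xi_i)\le j$ for large $i$. Choose $p^i\subset H_t(\xi_i)$ converging to $p$, and $q^i\in\operatorname{aff}p^i$ converging to $q$. For large $i$, the triple $(\xi_i,p^i,q^i)$ is a gap at time $t$. Apply the claim to it and pass to a limit. ∎

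Now let $t\ge T+6$ and $\dim H_t(\xi)=j$. Suppose some $q$ in the relative interior of $H_{T+6}(\xi)$ is not in $H_t(\xi)$. By (3.4), there is a gap $(\xi,p,q)$ at time $t$. Claim 3.3 gives gaps $(\zeta_i,p^i,q^i)$ at time $T+4$ that converge to $(\zeta,p,q)$, with $\zeta\sim_p\xi$.

By (3.3) and (3.4), both $H_{T+5}(\zeta)$ and $H_{T+5}(\xi)$ lie in $\operatorname{aff}p$. Hence $\zeta$ and $\xi$ are equal or linked at time $T+5$, and so $H_{T+6}(\xi)\subset H_{T+5}(\zeta)$.

Take a $j$-simplex in $H_{T+6}(\xi)$ with $q$ in its relative interior. By (G1), its vertices are limits of points of $H_{T+4}(\zeta_i)\subset\operatorname{aff}p^i$. The barycentric coordinates of $q^i$ with respect to these points converge to those of $q$. Thus $q^i\in H_{T+4}(\zeta_i)$ for large $i$, a contradiction.

Since $H_t(\xi)$ is closed, $H_t(\xi)=H_{T+6}(\xi)$. Fibers of dimension greater than $j$ are covered by (3.1). ∎

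## 4. Preliminaries

The first lemma is standard. The second adapts the construction of Azagra, Le Gruyer and Mudarra [1] to separate lower and upper constraints. The third follows the use of Helly's theorem in [8].

**Lemma 4.1.** *Let $F$ solve $\{\xi,\eta\}$, and put $D=D_{\xi\eta}(\nabla F(x))$. Then $D\ge0$, and $D=0$ implies $\nabla F(x)=\nabla F(y)$. If $[\nabla F]_\alpha\le1$, then*
$$|\nabla F(x)-\nabla F(y)|\le2D^{\alpha/(1+\alpha)}.$$

*Proof.* Subtract from $F$ its tangent plane at $x$. The result $u$ satisfies $u\ge0$ and $u(y)\le D$, which gives the first two assertions.

Let $s=|\nabla u(y)|$. Moving a distance $\rho=(s/2)^{1/\alpha}$ from $y$ in the direction $-\nabla u(y)$ lowers $u$ by at least $\rho(s-\rho^\alpha)=(s/2)^{1+1/\alpha}$. This quantity is therefore at most $D$. ∎

A *modulus* is a concave increasing bijection $\omega$ of $[0,\infty)$. Let $\psi_\omega$ be the inverse of the convex function $s\mapsto s\,\omega^{-1}(s)$. For $\omega(t)=t^\alpha$ we have $\psi_\omega(t)=t^{\alpha/(1+\alpha)}$.

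**Lemma 4.2.** *Let $M\ge1$. Suppose that vectors $g_\xi\in K(\xi)$ and $h_\eta\in\mathbb R^n$ satisfy*
$$|g_\xi-h_\eta|\le M\psi_\omega\big(D_{\xi\eta}(g_\xi)\big)\qquad(\xi\in E_-,\ \eta\in E_+).$$
*Then Problem 1.2 has a solution $F$ with $|\nabla F(z)-\nabla F(z')|\le CM^2\omega(|z-z'|)$, where $C$ is absolute. It lies above every plane $L_\xi(z)=a+g_\xi\cdot(z-x)$.*

*Proof.* Let $\varphi(\rho)=\int_0^\rho\omega\ge\rho\,\omega(\rho)/2$, and put
$$P_\eta(z)=b+h_\eta\cdot(z-y)+2M^2\varphi(|z-y|).$$
With $\delta=|g_\xi-h_\eta|$ and $\rho=|z-y|$, we have
$$L_\xi(z)-P_\eta(z)\le-\tfrac{\delta}{M}\,\omega^{-1}\big(\tfrac\delta M\big)+\delta\rho-M^2\rho\,\omega(\rho).$$
If $\delta\le M^2\omega(\rho)$, the last two terms have nonpositive sum. Otherwise $\delta/M>\omega(M\rho)$, and the first two terms have nonpositive sum. Hence the convex envelope $F$ of $\inf_\eta P_\eta$ satisfies $L_\xi\le F\le P_\eta$ for all $\xi$ and $\eta$.

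The gradient of $\varphi(|\cdot|)$ has modulus of continuity at most $3\omega$. So each $P_\eta$ satisfies
$$P(z+v)+P(z-v)-2P(z)\le CM^2|v|\,\omega(|v|).$$
This inequality passes to infima. It also passes to the convex envelope, whose values are infima of convex combinations of values. A convex function satisfying it is differentiable, with
$$0\le F(z+v)-F(z)-\nabla F(z)\cdot v\le CM^2|v|\,\omega(|v|).$$
The bound on $\nabla F$ follows. ∎

**Lemma 4.3.** *Let $\mathcal F\subset C^1(\mathbb R^n)$ be a compact convex set of convex functions. Suppose it contains a solution of every $S\subset E_-\cup E_+$ with $\#(S)\le3(n+1)^{L+1}$. Then there are nonempty compact convex sets*
$$\Gamma^L(\xi)\subset\dots\subset\Gamma^0(\xi)\subset K(\xi)\cap\{\nabla F(x):F\in\mathcal F\}$$
*with the following property. For $k<L$, $g\in\Gamma^{k+1}(\xi)$ and any $\xi',\eta$, some $F\in\mathcal F$ solves $\{\xi,\xi',\eta\}$ and satisfies $\nabla F(x)=g$ and $\nabla F(x')\in\Gamma^k(\xi')$.*

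*Proof.* Put $N_0=1$ and $N_{k+1}=(n+1)N_k+2$. Then $(n+1)N_L+1\le3(n+1)^{L+1}$. Define
$$\Gamma^k(\xi)=\bigcap_{\#(S)\le N_k}\{\nabla F(x):F\in\mathcal F\text{ solves }S\cup\{\xi\}\}.$$
These sets are nonempty by Helly's theorem, and they lie in $K(\xi)$ by Lemma 4.1.

Given $g,\xi',\eta$, consider the compact convex sets
$$\{\nabla F(x'):F\in\mathcal F\text{ solves }S\cup\{\xi,\xi',\eta\},\ \nabla F(x)=g\},\qquad\#(S)\le N_k.$$
Any $n+1$ of them meet, because $g\in\Gamma^{k+1}(\xi)$. So they have a common point, and it lies in $\Gamma^k(\xi')$. ∎

## 5. Stable bundles and the finiteness principle

We use the following theorem of Michael [13, Lemma 5.2]. A lower semicontinuous map from a metrizable space to the nonempty closed convex subsets of $\mathbb R^n$ has countably many continuous selections whose values are dense in every fiber.

*Proof of Theorem 1.4.* If $F$ is a solution, then Lemma 4.1 and induction give $\nabla F(x)\in H_t(\xi)$ for all $t$ and $\xi$.

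Conversely, suppose $H=H_{6n+7}$ has nonempty fibers. By Lemma 3.1 it is stable, so linked points have equal fibers.

The relation "equal or linked" is transitive. Indeed, if $\eta$ links $\xi$ to $\xi'$ and $\eta'$ links $\xi'$ to $\xi''$, then $\ell_{\xi''}=\ell_{\eta'}=\ell_{\xi'}=\ell_\eta$ on the common fiber. The relation is closed by (3.2). Hence the quotient of $E_-$ is compact and metrizable. By (G1), $H$ descends to a lower semicontinuous map on this quotient.

Take Michael's selections $g^1,g^2,\dots$. Put $g=\sum c_ig^i$, where $c_i>0$, $\sum c_i=1$ and $\sum c_i\sup|g^i|<\infty$. Then $\xi\mapsto g_\xi$ is a continuous selection of $H$ that agrees at linked points. Moreover, $D_{\xi\eta}(g_\xi)=0$ only if $\eta$ is tight for $\xi$.

So we may define $h_\eta=g_\xi$ whenever $D_{\xi\eta}(g_\xi)=0$. This function has a compact graph, so it is continuous, and we extend it continuously to $E_+$. By compactness, there is a modulus $\omega$ with
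$$|g_\xi-h_\eta|\le\omega(D_{\xi\eta}(g_\xi))\qquad\text{for all }\xi,\eta.$$
Since $\psi_\omega$ is concave, $\omega(t)=\psi_\omega(t\,\omega(t))\le M\psi_\omega(t)$ for $t$ in a bounded range. Lemma 4.2 now provides a solution. ∎

*Proof of Theorem 1.5.* Necessity is trivial. For sufficiency, let $\mathcal F$ be the closed convex hull of the given solutions. It is compact, because $C^1(\mathbb R^n)$ is a Fréchet space. Apply Lemma 4.3 with $L=6n+7$. By Theorem 1.4, it is enough to show that $\Gamma^k(\xi)\subset H_k(\xi)$ for $k\le L$.

Assume this for $k$, and let $g\in\Gamma^{k+1}(\xi)$. Rule (G1) follows from Lemma 4.3 and the equicontinuity of the gradients in $\mathcal F$. If $\eta$ links $\xi$ to $\xi'$ at time $k$, take $F$ as in Lemma 4.3. Lemma 4.1 gives
$$g=\nabla F(x)=\nabla F(y)=\nabla F(x')\in H_k(\xi').$$
This is (G2). ∎

## 6. Towers of convex sets

In this section and the next, $E$ is finite with $\operatorname{diam}E\le1$, and $E_-=E_+$ is the graph of $f$. We identify $x\in E$ with $(x,f(x))$, and we fix $0<\beta\le\frac12$.

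For $z\in E$, define
$$\Delta_z(g)=\max_{x\in E}\ell_x(g)-\ell_z(g),\qquad\Delta_z[S]=\sup_{g\in S}\Delta_z(g).$$
The function $\Delta_z$ is nonnegative, convex and $1$-Lipschitz, and its zero set is $K(z)$. On $K(x)$ it equals the affine function $D_{xz}$. Consequently, if $S\subset K(x)$ is convex, $q\in S$ and $M\ge1$, then
$$\Delta_z[S\cap B(q,Mr)]\le M\,\Delta_z[S\cap B(q,r)].\tag{6.1}$$

**Definition 6.1.** A *tower* over $X\subset E$ of height $L$, dimension $d$ and constant $\Lambda\ge1$ consists of nonempty compact convex sets
$$\Gamma_x^L\subset\dots\subset\Gamma_x^0\subset K(x)\qquad(x\in X)$$
with two properties. Their union has diameter at most $1$ and lies in a $d$-dimensional affine subspace $V$. For all $x,y\in X$ and $k<L$, each $g\in\Gamma_x^{k+1}$ has a *reply* $g'\in\Gamma_y^k$, meaning that
$$|g-g'|\le\Lambda\min\{\Delta_y(g),\Delta_x(g')\}^\beta.\tag{6.2}$$

For $z\in X$ we have $\Delta_z\le1$ on the tower. Also, (6.2) gives
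$$\operatorname{dist}(g,\Gamma_x^k)\le\Lambda\,\Delta_y[\Gamma_x^k]^\beta\qquad\text{for all }g\in\Gamma_y^{k+1}.\tag{6.3}$$

**Proposition 6.2.** *Let $d\ge1$ and $0<\gamma<\beta^d$. There is $L=L(d,\beta,\gamma)\ge1$ such that every tower of height $L$ and dimension $d$ has a selection $g_y\in\Gamma_y^0$ satisfying*

- **(a)** $|g_y-g_z|\le C\Delta_z(g_y)^\gamma$ *for* $y,z\in X$;
- **(b)** $\Delta_z[\Gamma_y^L]\le C\Delta_z(g_y)$ *for* $y\in X$ *and* $z\in E$.

*Here $C$ depends only on $d,\beta,\gamma,\Lambda$.*

Conclusion (a) is the one we need. Conclusion (b) says that $g_y$ stays about as far from each wall of $K(y)$ as $\Gamma_y^L$ allows, and it drives the induction.

*Proof for $d=1$.* We take $L=3$ and prove (a) with exponent $\beta$. Identify $V$ with $\mathbb R$.

If $\ell_x=\ell_y$ on $V$, then $\Delta_x=\Delta_y$ on $V$ and $\Gamma_x^{k+1}\subset\Gamma_y^k$. So it suffices to keep one point from each such class, and to find $g_y\in\Gamma_y^1$ satisfying (a), and (b) with $\Gamma_y^2$ in place of $\Gamma_y^L$. Order the remaining points by the slope of $\ell_x$ on $V$. If $x<y$, then $K(x)\cap V$ lies weakly to the left of $K(y)\cap V$.

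Fix $q_y\in\Gamma_y^3$, and set
$$r(y)=\min_x\max\{\operatorname{diam}\Gamma_x^1,\ \Delta_y[\Gamma_x^1]^\beta\}\le\operatorname{diam}\Gamma_y^1.$$
The interval $S_y=\Gamma_y^1\cap B(q_y,r(y))$ has length at least $r(y)$. Let $g_y$ be its midpoint. By (6.3), $\Gamma_y^2\subset B(q_y,Cr(y))$. So (6.1) gives
$$\Delta_z[\Gamma_y^2]\le C\Delta_z[S_y]\le2C\Delta_z(g_y).$$

For (a), assume by symmetry that $y<z$, and put $\epsilon=\Delta_z[S_y]$. Each $p\in S_y$ has a reply in $\Gamma_z^0$, so $\max\Gamma_y^1-p\le\Lambda\epsilon^\beta$. In particular $r(y)\le\Lambda\epsilon^\beta$. By (6.3), $q_z$ lies within $C\epsilon^\beta$ of $\Gamma_y^2$, and hence within $C\epsilon^\beta$ of $g_y$.

It remains to prove $r(z)\le C\epsilon^\beta$. Let $x$ attain the minimum defining $r(y)$, so that $\operatorname{dist}(q_y,\Gamma_x^1)\le\Lambda r(y)$. Note that $\Delta_z$ is nonincreasing to the left of $K(z)$.

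- If $x\le y$, then $q_y-\min\Gamma_y^1\le\Lambda r(y)$. So $\operatorname{diam}\Gamma_y^1\le C\epsilon^\beta$, and $\Delta_z[\Gamma_y^1]\le C\epsilon$ by (6.1). Use $y$ in the minimum defining $r(z)$.
- If $y<x\le z$, then $\Delta_z[\Gamma_x^1]\le\Delta_z(q_y)\le\epsilon$. Use $x$ in that minimum.
- If $z<x$, then $\Gamma_z^1$ lies between $q_y$ and $\Gamma_x^1$. So $r(z)\le\operatorname{diam}\Gamma_z^1\le\Lambda r(y)$. ∎

## 7. Main Proof

Let $d\ge2$, and assume Proposition 6.2 in dimension $d-1$. Choose $\gamma'<\beta^{d-1}$ and $0<\theta<1$ with
$$\beta\gamma'\big(1-(d+3)(1-\theta^2)\big)\ge\gamma.\tag{7.1}$$
Let $\lambda=L(d-1,\beta,\gamma')$, and choose $N\ge2$ with $\theta^{N-1}\le\beta$. Put
$$k_0=N\lambda+2,\qquad L=k_0+2.$$
Consider a tower of height $L$, and fix points $q_y\in\Gamma_y^L$.

Constants $c,C$ depend only on $d,\beta,\gamma,\Lambda$. Two such constants, first $C_1\ge1$ and then $c_1\le1$, will be chosen along the way. Constants written $C'$ are independent of these two choices. We take $C_1$ to be at least the constants $C'$ in (7.5) and (7.10).

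### 7.1. The local scale

We need a radius $r(y)$ at least of the order of $\operatorname{diam}\Gamma_y^{k_0+1}$ and at most $\operatorname{diam}\Gamma_y^{k_0}$. It must also vary slowly with $y$. We obtain it by letting each small fiber restrict the scale of the points it influences.

Let $\chi(t)=t+\Lambda t^\theta$, and let $\chi_i$ be its $i$-th iterate, with $\chi_0(t)=t$. Then
$$\chi_i(t+u)\ge\chi_i(t)+u,\qquad\chi_{N-1}(t)\ge\Lambda t^\beta\quad\text{for }t\le1.$$
For $1\le i\le N$, put
$$A_i=3\Lambda C_1^{N-i},\qquad S_y^i(s)=\Gamma_y^{i\lambda}\cap B(q_y,s^\beta).$$
We say that $y\in X$ is *$s$-pinned* if some $x\in X$ satisfies $\operatorname{diam}\Gamma_x^{k_0}\le s^\beta$ and
$$\Delta_z[\Gamma_x^{k_0}]\le A_i\,\Delta_z[S_y^i(s)]+\chi_{i-1}(s)\qquad(z\in E,\ 1\le i\le N).\tag{7.2}$$
This condition is closed and monotone in $s$. Let $\sigma(y)$ be the least $s\ge0$ for which it holds, and put $r(y)=\sigma(y)^\beta$. The choice $x=y$ shows that
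$$r(y)\le\operatorname{diam}\Gamma_y^{k_0}\le1.$$

**Lemma 7.1.** *Suppose that $s\le1$, that $\operatorname{diam}\Gamma_x^{k_0}\le s^\beta$, and that (7.2) holds for $i=1$. Then (7.2) holds for $i=N$, and $\Gamma_y^{k_0+1}\subset B(q_y,3\Lambda s^\beta)$.*

*Proof.* Taking $z=y$ gives $\Delta_y[\Gamma_x^{k_0}]\le s$. By (6.3), every point of $\Gamma_y^{k_0+1}$, including $q_y$, is within $\Lambda s^\beta$ of $\Gamma_x^{k_0}$. This proves the inclusion.

Each $p\in\Gamma_x^{k_0}$ has a reply $p'\in\Gamma_y^{N\lambda}$ with $|p-p'|\le\Lambda s^\beta$. Then $|p'-q_y|\le3\Lambda s^\beta$. By (6.1),
$$\Delta_z(p)\le3\Lambda\,\Delta_z[S_y^N(s)]+\Lambda s^\beta.\qquad∎$$

In particular,
$$\Gamma_y^{k_0+1}\subset B(q_y,3\Lambda r(y)).\tag{7.3}$$

**Lemma 7.2.** *Let $y$ be $s$-pinned, let $\delta\ge0$, and let $s'\ge\chi(s)+A_1\delta$. Suppose $y'\in X$ satisfies*
$$\Delta_z[S_y^{i+1}(s)]\le C_1\big(\Delta_z[S_{y'}^i(s')]+\delta\big)\qquad(z\in E,\ 1\le i<N).$$
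*Then $y'$ is $s'$-pinned.*

*Proof.* We may assume $s'\le1$. Keep the same $x$. For $i<N$, inequality (7.2) with index $i+1$ gives
$$\Delta_z[\Gamma_x^{k_0}]\le A_i\Delta_z[S_{y'}^i(s')]+A_i\delta+\chi_i(s),$$
and $A_i\delta+\chi_i(s)\le\chi_{i-1}(s')$. Lemma 7.1 supplies the case $i=N$. ∎

**Lemma 7.3.** *Let $y,z\in X$ and $\epsilon=\Delta_z[S_y^1(\sigma(y))]$. Then*
$$|q_y-q_z|\le C'(r(y)+\epsilon^\beta),\qquad r(z)\le C\big(r(y)^\theta+\epsilon^{\beta^2}\big).\tag{7.4}$$

*Proof.* By (7.3) and (6.1), $\Delta_z[\Gamma_y^{k_0+1}]\le3\Lambda\epsilon$. Now (6.3) and (7.3) give the first bound.

Put $s=\sigma(y)$, $\delta=\Lambda\epsilon^\beta$ and $s'=\chi(s)+A_1\delta$. Then $s'\ge\max\{s,\epsilon\}$. Each $p\in S_y^{i+1}(s)$ has a reply $p'\in\Gamma_z^{i\lambda}$ within distance $\delta$. The first bound gives $|p'-q_z|\le C'(s')^\beta$. Hence, by (6.1),
$$\Delta_w[S_y^{i+1}(s)]\le C'\big(\Delta_w[S_z^i(s')]+\delta\big)\qquad(w\in E).\tag{7.5}$$
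Lemma 7.2 gives $\sigma(z)\le s'$, which is the second bound. ∎

### 7.2. Anchors and slices

For each power of two $r\le1$, fix a maximal $(r/100)$-separated subset of $V$.

If $r(x)>0$, let $r_x$ be the power of two with $r_x\le r(x)<2r_x$. There is a point $p_x\in\Gamma_x^{k_0}$ with $|p_x-q_x|=r_x/2$. Choose points $u,v$ of the separated set for $r_x$ within $r_x/100$ of $q_x$ and $p_x$, respectively. We call $(r_x,u,v)$ the *anchor* of $x$.

Fix an anchor $\nu=(r,u,v)$, and write $r_\nu=r$. We use the following notation.

- $Y_\nu$ is the set of points whose anchor is $\nu$.
- $m=m_\nu$ is the midpoint of $[u,v]$, and $V_\nu$ is the perpendicular bisector of $[u,v]$ in $V$.
- $X_\nu\supset Y_\nu$ is the set of $y\in X$ for which $\Gamma_y^{k_0-2}$ contains points $u_y\in B(u,r/10)$ and $v_y\in B(v,r/10)$.

The points $u_y$ and $v_y$ lie in $B(m,r/2)$. They are on opposite sides of $V_\nu$, at distance at least $r/8$ from it. For $y\in X_\nu$ and $0\le k\le k_0-2$, define the nonempty set
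$$\tilde\Gamma_y^k=\Gamma_y^k\cap V_\nu\cap B(m,(k_0-k)r).$$

Let $p\in\Gamma_y^k\cap B(m,Mr)$, where $M\ge1$. The segment from $p$ to one of $u_y,v_y$ meets $V_\nu$ at a point $p^*\in\Gamma_y^k\cap B(m,Mr)$. The weight of $p$ in $p^*$ is at least $1/(9M)$, and
$$|p-p^*|\le12M\operatorname{dist}(p,V_\nu),\qquad\Delta_z(p)\le9M\Delta_z(p^*).\tag{7.6}$$
Alternatively, we may first contract $p$ towards $u_y$ by the factor $1/(2M)$, which brings it into $B(m,2r)$. Applying the same operation then produces a point $p^{**}\in\tilde\Gamma_y^k$ with
$$\Delta_z(p)\le36M\Delta_z(p^{**}).\tag{7.7}$$

We claim that the sets $\tilde\Gamma_y^k$ form a tower over $X_\nu$ of dimension $d-1$ and constant $C'$. Let $g\in\tilde\Gamma_x^{k+1}$, let $g'\in\Gamma_y^k$ be a reply, and put $\rho=|g-g'|$.

- If $\rho\le r$, then (7.6) with $M=k_0-k$ shows that $(g')^*\in\tilde\Gamma_y^k$ is a reply with constant $C'$.
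- If $\rho>r$, use (7.7) with $M=k_0\rho/r$. Then $|g-(g')^{**}|\le2k_0r$. Moreover $\Delta_y(g)\ge(r/\Lambda)^{1/\beta}$, and
$$\Delta_x((g')^{**})\ge\frac{r}{36k_0\rho}\,(\rho/\Lambda)^{1/\beta}\ge\frac{r^{1/\beta}}{C'}.$$
So $(g')^{**}$ is a reply with constant $C'$.

For each $0\le i<N$, apply the induction hypothesis to levels $i\lambda,\dots,(i+1)\lambda$ of this tower. With (7.7), we obtain selections $h_y^i=h_y^{\nu,i}\in\tilde\Gamma_y^{i\lambda}$ on $X_\nu$ such that
$$|h_y^i-h_z^i|\le C'\Delta_z(h_y^i)^{\gamma'}\qquad(z\in X_\nu),\tag{7.8}$$
$$\Delta_z[\Gamma_y^{(i+1)\lambda}\cap B(m,Mr)]\le C'M\,\Delta_z(h_y^i)\qquad(z\in E,\ M\ge1).\tag{7.9}$$

### 7.3. Cutoff functions

The selections $h^0$ will be patched together. The others serve to build the cutoffs. Put $\delta_\nu=c_1r_\nu^{1/\beta}$, and define
$$\phi_\nu(y)=\max_{x\in Y_\nu}\Big(1-\delta_\nu^{-1}\max_{1\le i<N}|h_y^i-h_x^i|\Big)_+\qquad(y\in X_\nu).$$
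Set $\phi_\nu=0$ off $X_\nu$. Note that $\phi_\nu=1$ on $Y_\nu$. We call $\nu$ *active* at $y$ if $\phi_\nu(y)>0$.

**Lemma 7.4.** *Let $c_1$ be small enough, and let $\nu=(r,u,v)$ be active at $y$. Then:*

1. *$\Gamma_y^{k_0-1}$ meets both $B(u,r/20)$ and $B(v,r/20)$;*
2. *$|q_y-m_\nu|\le C'(r+r(y))$;*
3. *$r\le Cr(y)^\theta$.*

*Proof.* Choose $x\in Y_\nu$ with $|h_y^i-h_x^i|<\delta_\nu$ for $1\le i<N$. Then $\Delta_y(h_x^1)<\delta_\nu$. By (7.9), $\Delta_y\le C'\delta_\nu$ at $q_x$ and at $p_x$. For small $c_1$, these points have replies within distance $r/50$, in $\Gamma_y^{k_0+1}$ and $\Gamma_y^{k_0-1}$ respectively. This gives (1), and with (7.3) it gives (2).

For (3), put $s=\sigma(y)$ and $s'=\frac12r^{1/\beta}$, and suppose that $\chi(s)\le s'/2$. If $c_1\le1/(4A_1)$, then $s'\ge\chi(s)+A_1\delta_\nu$. Also $r(y)\le r$, so (2) gives $S_y^{i+1}(s)\subset B(m_\nu,C'r)$. Finally, $h_x^i\in\Gamma_x^{i\lambda}\cap B(q_x,(k_0+1)r)$ and $(s')^\beta\ge r/2$. Thus (7.9) and (6.1) give
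$$\Delta_z[S_y^{i+1}(s)]\le C'\big(\Delta_z(h_x^i)+\delta_\nu\big)\le C'\big(\Delta_z[S_x^i(s')]+\delta_\nu\big).\tag{7.10}$$
By Lemma 7.2, $\sigma(x)\le s'$. This contradicts $r(x)\ge r$. Hence $\chi(\sigma(y))>r^{1/\beta}/4$, which implies (3). ∎

### 7.4. Patching

Put $w_\nu=r_\nu^{d+1}\delta_\nu\phi_\nu$ and $W=\sum_\nu w_\nu$.

If $r(y)=0$, no anchor is active at $y$, and we set $g_y=q_y$. If $r(y)>0$, the anchor of $y$ contributes $c_1r_y^{d+1+1/\beta}$ to $W(y)$. In that case we set
$$\pi_\nu(y)=\frac{w_\nu(y)}{W(y)},\qquad g_y=\sum_\nu\pi_\nu(y)\,h_y^{\nu,0}\in\Gamma_y^0.$$

*Proof of (b).* Suppose $r(y)>0$. By Lemma 7.4(2), at most $C(1+r(y)/r)^d$ anchors of scale $r$ are active at $y$. So the anchors with $r_\nu<r_y$ have total weight at most $Cr_y^{d+1+1/\beta}$. The remaining anchors therefore carry at least a fraction $c$ of $W(y)$.

For each of those that is active, $S_y^1(\sigma(y))\subset B(m_\nu,Cr_\nu)$. Since $\Delta_z$ is affine on $K(y)$, (7.9) with $i=0$ gives
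$$\Delta_z[S_y^1(\sigma(y))]\le C\Delta_z(g_y).\tag{7.11}$$
This inequality is trivial if $r(y)=0$. Conclusion (b) follows from (7.11), (7.3) and (6.1).

*Proof of (a).* Fix $y,z\in X$. Write $\epsilon=\Delta_z(g_y)$ and $r=r(y)$, and put
$$R=\max\{r,\epsilon^{\beta\gamma'}\}^{\theta^2}.$$
Recall that $\gamma'\le\beta$. By (7.11) and Lemmas 7.3 and 7.4, the quantities $r(y)$, $r(z)$ and $|q_y-q_z|$ are at most $CR$. Every anchor active at $y$ or $z$ satisfies
$$r_\nu\le CR,\qquad|m_\nu-q_y|\le CR.\tag{7.12}$$
In particular $|g_y-g_z|\le CR$. If $r\le\epsilon^{\beta\gamma'}$, this proves (a), by (7.1).

Assume now that $r>\epsilon^{\beta\gamma'}$, and put $\kappa=R/r=r^{\theta^2-1}\ge1$. By (7.11) and (6.1),
$$\Delta_z(p)\le C\big(1+|p-q_y|/R\big)\,\kappa\epsilon\qquad(p\in\Gamma_y^\lambda).\tag{7.13}$$

**Claim 7.5.** *Every anchor satisfies $|\phi_\nu(y)-\phi_\nu(z)|\le C(\kappa\epsilon)^{\gamma'}/\delta_\nu$.*

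*Proof of Claim 7.5.* We may assume that $\nu$ is active at $y$ or at $z$. If both points lie in $X_\nu$, apply (7.8), (7.12) and (7.13) to the points $h_y^i\in\Gamma_y^\lambda$, for $1\le i<N$.

Otherwise, $\nu$ is active at one point and the other point is outside $X_\nu$. Take the two vectors given by Lemma 7.4(1) at the active point. One of them, $p$, has a reply $p'$ at the other point with $\rho:=|p-p'|>r_\nu/20$.

Let $\bar p$ be whichever of $p,p'$ belongs to the fiber of $y$. Then $\bar p\in\Gamma_y^\lambda$ and $|\bar p-q_y|\le\rho+CR$. By (6.2) and (7.13),
$$\rho\le\Lambda\Delta_z(\bar p)^\beta\le C(1+\rho/R)(\kappa\epsilon)^\beta.$$
Hence $(\kappa\epsilon)^\beta\ge c\min\{\rho,R\}\ge cr_\nu$. It follows that $(\kappa\epsilon)^{\gamma'}\ge c\delta_\nu$, and the claim holds because $0\le\phi_\nu\le1$. ∎

By (7.12), the sum of $r_\nu^{d+1}$ over the anchors active at $y$ or $z$ is at most $CR^{d+1}$. Therefore
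$$\tau:=\frac1{W(y)}\sum_\nu|w_\nu(y)-w_\nu(z)|\le C\kappa^{d+2}r^{-1/\beta}\epsilon^{\gamma'}.$$

If $W(z)=0$, then $\tau=1$ and $|g_y-g_z|\le CR\tau$. Otherwise $\sum_\nu|\pi_\nu(y)-\pi_\nu(z)|\le2\tau$. All the points being averaged lie in $B(q_y,CR)$, so
$$|g_y-g_z|\le CR\tau+\sum_\nu\min\{\pi_\nu(y),\pi_\nu(z)\}\,|h_y^{\nu,0}-h_z^{\nu,0}|.$$
By (7.8) and Jensen's inequality, the last sum is at most $C\epsilon^{\gamma'}$. Finally, since $r>\epsilon^{\beta\gamma'}$,
$$R\tau\le C\,r^{\,1-1/\beta-(d+3)(1-\theta^2)}\,\epsilon^{\gamma'}\le C\epsilon^{\beta\gamma'(1-(d+3)(1-\theta^2))}\le C\epsilon^\gamma.$$
This proves (a), and with it Proposition 6.2. ∎

### 7.5. Proof of Theorem 1.6(1)

Put $\beta=\alpha/(1+\alpha)$ and $\gamma=\alpha'/(1+\alpha')$. The condition $\alpha'<\alpha_n$ says that $\gamma<\beta^n$. Set
$$L=L(n,\beta,\gamma),\qquad k=3(n+1)^{L+1},\qquad k^\sharp=(n+1)k+1.$$
After rescaling, $\operatorname{diam}E\le1$ and $M=\frac12$, and we must prove $[\nabla F]_{\alpha'}\le C$.

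Suppose first that $E$ is finite, and fix $x_0\in E$. For $\#(S)\le k$, consider the set of gradients $\nabla F(x_0)$ of the convex interpolants on $S\cup\{x_0\}$ with $[\nabla F]_\alpha\le\frac12$. These finitely many convex sets have a common point, by Helly's theorem. After subtracting an affine function, we may assume that this point is $0$ and that $f(x_0)=0$.

Apply Lemma 4.3 to
$$\mathcal F=\{F\text{ convex}:F(x_0)=0,\ \nabla F(x_0)=0,\ [\nabla F]_\alpha\le\tfrac12\}.$$
The resulting sets lie in $B(0,\frac12)$. By Lemma 4.1, they form a tower of dimension $n$ with constant $2$. Proposition 6.2 gives $g_x\in K(x)$ with $|g_x-g_y|\le CD_{xy}(g_x)^\gamma$. Lemma 4.2, with $h=g$ and $\omega(t)=t^{\alpha'}$, gives the extension.

If $E$ is infinite, consider the finite subsets of $E$ that contain a fixed affine basis of its affine hull. Compose their extensions with the orthogonal projection onto that hull. The resulting functions lie in a compact subset of $C^1(\mathbb R^n)$, and a cluster point is the required extension. ∎

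## 8. Sharpness of the exponent

We prove Theorem 1.6(2). Fix $k$. Let $\beta=\alpha/(1+\alpha)$ and $\gamma=\alpha'/(1+\alpha')$, so that $\gamma>\beta^n$. For small $t>0$, put
$$s_0=t^{1+\alpha},\qquad s_j=s_{j-1}^\beta\quad(1\le j\le n).$$
Then $ts_1=s_0$. In this section, constants may depend on $k,n,\alpha,\alpha'$ but not on $t$.

We build a polygonal path whose edges point in positive coordinate directions. Along it we define a piecewise constant vector $g$, starting from $0$.

- A *block of order $1$* consists of three edges in the direction $e_1$, of lengths $2$, $2t$ and $2$. At the midpoint of the short edge, $g$ increases by $s_1e_1$.
- A *block of order $j\ge2$* consists of an edge of length $2$ in the direction $e_j$, then $k+1$ blocks of order $j-1$, then another edge of length $2$ in the direction $e_j$. At one point strictly between these two edges, $g$ increases by $s_je_j$.

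We call each such increase the *turn* of its block. The whole path is one block of order $n$.

Let $E$ consist of the endpoints and midpoints of the edges of length $2$. Let $f(x)$ be the integral of $g\cdot dp$ along the path up to $x$. For $j\ge2$, the sub-blocks of a block of order $j$ have no edges in the direction $e_j$. So $f$ does not depend on where the turns of order at least $2$ are placed.

**Subsets of $k$ points.** Let $S\subset E$ with $\#(S)\le k$. In each block of order at least $2$, some sub-block has no point of $S$ in its interior. Place the turn in that interior. This defines $g_x$ for every $x\in S$.

If $x$ precedes $y$ on the path, then
$$D_{xy}(g_x)=\int_x^y(g-g_x)\cdot dp,\qquad D_{yx}(g_y)=\int_x^y(g_y-g)\cdot dp.$$
Both integrands are nonnegative. If $g_x\ne g_y$, let $j$ be the highest order of a turn between $x$ and $y$. Then $|g_x-g_y|\le Cs_j$.

If $j=1$, a whole short edge lies between $x$ and $y$, and both integrals are at least $ts_1=s_0$. If $j\ge2$, a whole block of order $j-1$ lies between them, and both integrals are at least $s_{j-1}$. In every case,
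$$|g_x-g_y|\le C\min\{D_{xy}(g_x),D_{yx}(g_y)\}^\beta.$$
By Lemma 4.2, $f|_S$ has a convex interpolant with $[\nabla F^S]_\alpha\le C$.

**The whole set.** Suppose that $F$ is a convex extension of $f$ with $[\nabla F]_{\alpha'}\le M'$.

On each edge of length $2$, $F$ agrees with an affine function at three points, so it is affine along that edge. By Lemma 4.1, $\nabla F$ is constant there. Across a short edge from $x$ to $y$, we have $D_{xy}(\nabla F(x))=s_0$. So by Lemma 4.1, $\nabla F$ changes across it by at most $2(M')^{1-\gamma}s_0^\gamma$.

On the other hand, $\partial_nF$ equals $0$ on the first edge of the path and $s_n$ on the last. The number of edges does not depend on $t$. Hence
$$s_0^{\beta^n}=s_n\le C(M')^{1-\gamma}s_0^\gamma.$$
Since $\gamma>\beta^n$, this forces $M'\to\infty$ as $t\to0$, while $\operatorname{diam}E$ stays bounded. As $k$ was arbitrary, Theorem 1.6(2) follows. ∎
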